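# Computing Frobenius Normal Forms in the Time of Matrix Multiplication via Unfolding to Path Modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Frobenius normal form classifies square matrices over a field up to similarity. Suppose that $n\times n$ matrices can be multiplied in $O(n^\omega)$ field operations, where $\omega>2$. It has been an open question whether the Frobenius form can be computed deterministically within the same bound, and whether a transformation matrix can be. We answer both parts affirmatively over every field. We *unfold* the associated module along paths and *fold* the short intervals back to direct summands. A second folding shows that the complement of these summands has a much smaller presentation, on which we recurse. More generally, the algorithm computes the Smith form of a nonsingular $m\times m$ polynomial matrix of degree $d$, with a cyclic decomposition of its cokernel, deterministically in $O(m^\omega d\log^{O(1)}(2d))$ operations.

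## 1 Introduction

A matrix $A\in K^{n\times n}$ turns $K^n$ into a module over $K[x]$, and this module is a direct sum of cyclic modules. The *Frobenius normal form* of $A$ records the decomposition. It determines the minimal and characteristic polynomials and the similarity class of $A$.

Inversion, rank and determinant were reduced to matrix multiplication decades ago [3]. Neiger and Pernet [14] single out the corresponding reduction for characteristic polynomials, minimal polynomials and Frobenius forms as a major challenge. For the characteristic polynomial, Keller-Gehrig [12] obtained $O(n^\omega\log n)$ operations, and a deterministic $O(n^\omega)$ bound was reached in [14].

For the Frobenius form, Pernet and Storjohann [16] gave a Las Vegas $O(n^\omega)$ algorithm, which needs a large field and returns no transformation matrix. Storjohann [18] computed the form and a transformation deterministically in $O(n^\omega\log n\log\log n)$ operations. The best bound we know of is $O(n^\omega(\log\log n)^2)$, due to Neiger, Pernet and Villard [15]. They state as an open question whether $O(n^\omega)$ can be reached deterministically, and whether it can be reached for the transformation [15, Section 5.1].

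In this paper we settle this question. Our approach resembles that of Dey and Xin [5], who find summands of a persistence module over a poset. They unfold the module along a path, decompose the result into intervals, correct the representatives of some intervals, and fold these back to summands. We carry their correction step, and their language of folding, over to $K[x]$-modules. They seek the intervals that span the whole path. For us the roles are reversed: the short intervals fold back to summands, and the full ones are shown to be few.

The algorithm works on polynomial matrices and so computes their Smith forms. One might hope to use an existing Smith form algorithm instead. For an $m\times m$ matrix of degree $d$, the algorithm of [19] is quasi-linear in $m^\omega d$, but it is randomized and carries a factor $\log^2m$. Deterministic elimination modulo the determinant [17] costs about $m^{\omega+1}d$. Fast deterministic algorithms are known for the Hermite form and the determinant [13], but they also carry factors $\log m$, and they do not give the invariant factors.

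The highlights of our results are as follows. All algorithms are deterministic and work over any field.

- The Frobenius form and a transformation matrix can be computed in $O(n^\omega)$ operations (Theorem 6.1).
- The Smith form of a nonsingular polynomial matrix, with generators of the cyclic summands, can be computed in $O(m^\omega d\log^{O(1)}(2d))$ operations (Theorem 5.1). To our knowledge, no published deterministic algorithm achieves this even up to factors $\log m$.
- Minimal polynomials, similarity with a witness, and maximal Krylov bases all cost $O(n^\omega)$ (Corollary 6.1). The last improves the $O(n^\omega\log\log n)$ bound that is the main result of [15].

## 2 Preliminaries and idea

### 2.1 Modules and representatives

Let $K$ be a field and $R=K[x]$. For $P\in R^{r\times c}$ put $M(P)=R^r/PR^c$. We write $e_i$ for the unit vectors, and use the same symbol for a vector and its class. The *order* of a torsion element is the monic generator of its annihilator.

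Let $P\in R^{m\times m}$ be nonsingular of degree at most $d$, where $d\ge1$. Then $\dim_KM(P)=\deg\det P\le md$, and
$$M(P)\cong R/(s_1)\oplus\dots\oplus R/(s_m),\qquad s_m\mid\dots\mid s_1,$$
for unique monic $s_i$, the *invariant factors*. They are the diagonal entries of the Smith form of $P$. Note that we list the largest one first.

Multiplication by $P^{-1}$ embeds $M(P)$ in $(K(x)/R)^m$. We store elements through this embedding.

**Definition 2.1.** The *representative* of $v\in M(P)$ of order $g$ is the vector $y\in R^m$ with $\deg y<\deg g$ and $y/g\equiv P^{-1}v \pmod{R^m}$. Thus $v$ is the class of $Py/g$. A *cyclic decomposition* of $M(P)$ is a list of pairs $(g_j,y_j)$, the orders and representatives of nonzero elements $v_j$ such that $M(P)=\bigoplus_jRv_j$.

This encoding is the polynomial analogue of the Smith massagers of [2].

For a module $X$ and a polynomial $q$, let $X_q$ consist of the elements killed by a power of $q$. If $X$ is killed by a product of powers of pairwise coprime polynomials $q$, then $X=\bigoplus_qX_q$, compatibly with submodules and quotients. For a submodule $X'\subseteq X$, repeated substitution gives
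$$X=X'+\rho X\ \text{ and }\ \rho\in R\text{ acts nilpotently on }X_q\quad\Longrightarrow\quad X'_q=X_q. \tag{1}$$

The *$\delta$-slices* of a polynomial vector $u$ are the vectors $u_\ell$ of degree less than $\delta$ with $u=\sum_\ell x^{\ell\delta}u_\ell$.

### 2.2 Cost model and known tools

As in [14, 15], we count field operations, including zero tests. We fix any algorithm that multiplies $n\times n$ matrices in $O(n^\omega)$ operations, with $2<\omega\le3$. Thus $\omega$ is the exponent of the chosen subroutine, and logarithmic factors cannot be absorbed into it. Put
$$C(m,d)=m^\omega d\log^\gamma(2d),$$
where logarithms are in base $2$ and $\gamma$ is a sufficiently large absolute constant. Since $\omega>2$,
$$m^2d\log^\gamma(2md)=O(C(m,d)). \tag{2}$$

A *coprime base* of a list of monic polynomials is a set of pairwise coprime, nonconstant, monic divisors of its members such that every member is a product of their powers.

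**Fact 2.1** ([1, 4, 6]). On polynomials of total size $N$, the following cost $O(N\log^{O(1)}(2N))$: products, division, extended gcd, simultaneous reduction, Chinese remaindering, and computing a coprime base together with the factorization of each input over it. Two $m\times m$ matrices of degree at most $d$ can be multiplied in $O(m^\omega d\log^{O(1)}(2d))$ operations.

A matrix is *column reduced* if the leading coefficient vectors of its columns are independent. *Row reduced* is defined likewise. If $W$ is row reduced and $B=TW$, then $\deg T\le\deg B$, by the predictable degree property [11].

**Fact 2.2** ([21]; cost analysis in [14, Lemma 2.10]). Let $B\in R^{r\times c}$ have rank $r$ and degree at most $d$, with $c\le m$. A column reduced basis of its right kernel can be computed in $O(C(m,d))$ operations. Its column degrees sum to at most $rd$.

Replacing $B$ by $\operatorname{diag}(B,I_m)$ reduces Fact 2.2 to the case $c\le2r$.

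### 2.3 Idea of unfolding to paths

We unfold $M=M(P)$ in two ways. First, a prime $p\in R$ gives the diagram
$$M/pM\xrightarrow{\ p\ }pM/p^2M\xrightarrow{\ p\ }p^2M/p^3M\xrightarrow{\ p\ }\cdots \tag{3}$$
of vector spaces over $R/(p)$. A summand $R/(p^a)$ unfolds into an interval, or *bar*, on the first $a$ points. Computing modulo a polynomial $h$ shows the first $\operatorname{ord}_p h$ points of this path, which we call the *window*.

A bar that ends inside the window has the right length, but its generator may not generate a summand of $M$. For example, let $M=Ra\oplus Rb$, with $a,b$ of orders $x^3,x$, and let $h=x^2$. The elements $a$ and $b+xa$ decompose $M/hM$, and the second has order $x$ there. In $M$ it has order $x^2$ and generates no summand. Subtracting $xa$ repairs this. We show that such a conversion is always possible.

We can only afford $\deg h=O(d)$, which suffices for the primes of high multiplicity. For the other primes we unfold $M$ along its generators, adding one at a time. At a prime of low multiplicity, most arrows of this path are identities and can be folded away. For example, $P=\operatorname{diag}(x,x,x-1,x-1)$ needs only $e_1,e_2$ at $x$ and only $e_3,e_4$ at $x-1$. Superposing the two folded paths gives the generators $(1-x)e_1+xe_3$ and $(1-x)e_2+xe_4$.

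Together, the two steps split off summands and leave a complement with $O(m/\lambda)$ generators and relations of degree $O(\lambda^2d)$, for any constant $\lambda$. Hence $m^\omega d$ is multiplied by $O(\lambda^{2-\omega})$, and the costs form a geometric series.

## 3 Folding and unfolding

In this section $P\in R^{m\times m}$ is nonsingular of degree at most $d$, and $M=M(P)$.

### 3.1 Unfolding along the generators

The following specializes the definitions of [5] to paths.

**Definition 3.1.** A *path module* is a diagram $X_0\to X_1\to\dots\to X_m$. A *folding* is an order-preserving surjection $\psi:\{0,\dots,m\}\to\{0,\dots,r\}$. The path module is *$\psi$-foldable* if $X_i=X_{i'}$ whenever $\psi(i)=\psi(i')$.

The *flag* of $P$ is the path module $0=F_0\subseteq\dots\subseteq F_m=M$, where $F_i=\langle e_1,\dots,e_i\rangle$. Let $f_i$ be monic with $F_i/F_{i-1}\cong R/(f_i)$. These *flag polynomials* are the diagonal of the Hermite form of $P$, and their product is $s_1\cdots s_m$.

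Fix a coprime base $\mathcal Q$ of $f_1,\dots,f_m$. Write $f_1\cdots f_m=\prod_{q\in\mathcal Q}q^{\mu_q}$ and $S_q=\{i:q\mid f_i\}$. Then
$$|S_q|\le\mu_q,\qquad \sum_q\mu_q\deg q\le md. \tag{4}$$

For $j\ge1$, let $w_j$ be the product of all $q\in\mathcal Q$ with $|S_q|\ge j$. Define $u_j\in R^m$ by $\deg u_j<\deg w_j$ and
$$u_j\equiv e_{i(q,j)}\pmod q\qquad\text{whenever }|S_q|\ge j, \tag{5}$$
where $i(q,j)$ is the $j$th smallest element of $S_q$. If $w_j=1$, then $u_j=0$.

**Proposition 3.1.** We have $\sum_j\deg w_j\le md$, and $M_q\subseteq\langle u_1,\dots,u_{|S_q|}\rangle$ for every $q\in\mathcal Q$.

*Proof.* The sum equals $\sum_q|S_q|\deg q$, so the bound follows from (4).

If $i\notin S_q$, then $f_i$ is coprime to $q$, so $(F_i)_q=(F_{i-1})_q$. Thus the $q$-part of the flag is foldable along $\psi_q(i)=|S_q\cap\{1,\dots,i\}|$. The $j$th arrow of the folded path adds the $q$-component of $e_{i(q,j)}$. Hence the $e_i$ with $i\in S_q$ generate $M_q/qM_q=M/qM$. By (5), $M=\langle u_1,\dots,u_{|S_q|}\rangle+qM$. Now apply (1). ∎

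Combining local generators by Chinese remaindering is a classical device. What folding adds is the degree bound: a factor $q$ contributes to the degrees of only $|S_q|$ of the vectors $u_j$.

### 3.2 Folding short bars back

**Definition 3.2.** Let $h$ be monic. A *window form* of $P$ modulo $h$ consists of monic polynomials $g_m\mid\dots\mid g_1\mid h$ and matrices $V=(v_1\cdots v_m)$ and $Y=(y_1\cdots y_m)$, reduced and invertible modulo $h$, such that
$$PY\equiv V\operatorname{diag}(g_1,\dots,g_m)\pmod h. \tag{6}$$
For $h=1$ we take $V=Y=0$.

By (6), $M/hM$ is the direct sum of the cyclic modules generated by the $v_j$, and $v_j$ has order $g_j$ there. Uniqueness of invariant factors gives $g_j=\gcd(s_j,h)$.

Write $Py_j=g_jv_j+hb_j$ with $b_j\in R^m$. The *converted* generator is
$$\hat v_j=Py_j/g_j=v_j+(h/g_j)b_j. \tag{7}$$
It satisfies $g_j\hat v_j=0$ in $M$.

The hypothesis of the next proposition says that, for every prime $p\mid h$, at most $k$ bars of (3) fill the window. In the language of [5], the generalized rank of the truncated path module is at most $k$.

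**Proposition 3.2.** Let $0\le k\le m$. Suppose that $\operatorname{ord}_ps_j<\operatorname{ord}_ph$ for all $j>k$ and all primes $p\mid h$. Put $X=\langle v_1,\dots,v_k\rangle+hM$, and let $\rho$ be the product of the distinct primes dividing $h$. Then:

1. $M=X\oplus\bigoplus_{j>k}R\hat v_j$. For $j>k$, the element $\hat v_j$ has order $g_j$ and representative $y_j\bmod g_j$.
2. $X=\langle v_1,\dots,v_k\rangle+\rho X$.

*Proof.* Let $E=\bigoplus_{j>k}R/(g_j)$. The decomposition of $M/hM$ gives a surjection $\pi:M\to E$ with kernel $X$, which sends $v_j$ to the generator of index $j$ for $j>k$. Define $\sigma:E\to M$ by sending that generator to $\hat v_j$.

By hypothesis, $\rho$ divides $h/g_j$ for $j>k$. So (7) gives $\pi\sigma=\mathrm{id}+\theta$ with $\theta(E)\subseteq\rho E$. A power of $\rho$ kills $E$, so $\theta$ is nilpotent and $\pi\sigma$ is an automorphism. Therefore $\sigma$ is injective and $M=\ker\pi\oplus\sigma(E)$. Together with $P^{-1}\hat v_j=y_j/g_j$, this proves the first claim.

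The $v_j$ generate $M$ modulo $\rho M$, and $v_j\equiv\hat v_j$ modulo $\rho M$ for $j>k$. Hence $M=\langle v_1,\dots,v_k\rangle+\sigma(E)+\rho M$. Projecting onto $X$ along $\sigma(E)$ proves the second claim. ∎

### 3.3 The complement

Fix $1\le k\le m$ and an integer $D\ge 2md/k$. Call $q\in\mathcal Q$ *heavy* if $\mu_q>k$, and *light* otherwise. Put
$$h=\prod_{q\text{ heavy}}q^{\lceil\mu_q/k\rceil}. \tag{8}$$
Take a window form modulo $h$. Let $G$ be the matrix whose columns are $v_1,\dots,v_k$ and the vectors $hz$, where $z$ runs through the nonzero $D$-slices of $u_1,\dots,u_k$.

**Theorem 3.1.** The polynomial $h$ has degree at most $D$ and satisfies the hypothesis of Proposition 3.2. The matrix $G$ has at most $3k$ columns and degree at most $2D$. Its columns generate the complement $X$.

*Proof.* For heavy $q$ we have $\lceil\mu_q/k\rceil\le2\mu_q/k$. So $\deg h\le D$ by (4), and $\deg G\le2D$. By Proposition 3.1, there are at most $k+md/D\le2k$ slices.

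Let $p$ be a prime dividing a heavy $q$, and let $j>k$. Then
$$j\operatorname{ord}_ps_j\le\sum_i\operatorname{ord}_ps_i=\mu_q\operatorname{ord}_pq\le k\operatorname{ord}_ph.$$
Hence $\operatorname{ord}_ps_j<\operatorname{ord}_ph$.

Let $X'$ be generated by the columns of $G$. Clearly $X'\subseteq X$, and we compare their $q$-parts.

- If $q$ is heavy, then $\rho$ acts nilpotently on $X_q$. So $X'_q=X_q$ by the second claim of Proposition 3.2 and (1).
- If $q$ is light, then $|S_q|\le k$ and $h$ acts invertibly on $M_q$. Proposition 3.1 gives $X'\supseteq h\langle u_1,\dots,u_k\rangle\supseteq hM_q=M_q$.

Thus $X'=X$. ∎

## 4 Presentations of submodules and quotients

To recurse, we need square presentations whose entries all have small degree. Fact 2.2 bounds only the sum of the column degrees. We balance them by partial linearization, a standard technique (see [8]), in the following form.

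Let $N\in R^{r\times c}$ and $\delta\ge1$. Choose integers $L_j\ge0$ such that the $j$th column $N_j$ has degree less than $(L_j+1)\delta$, and put $L=\sum_jL_j$. Let $N_{j,0},\dots,N_{j,L_j}$ be the $\delta$-slices of $N_j$, and define the *tails*
$$N_{j,\ge\ell}=\sum_{i\ge\ell}x^{(i-\ell)\delta}N_{j,i}.$$
Extend $R^r$ to $R^{r+L}$ by new unit vectors $z_{j,\ell}$ for $1\le\ell\le L_j$, and set $z_{j,0}=z_{j,L_j+1}=0$. Define two matrices, with columns indexed by the pairs $(j,\ell)$, $0\le\ell\le L_j$:

- $N^\flat\in R^{r\times(c+L)}$ has columns $N_{j,\ell}$.
- $N^\sharp\in R^{(r+L)\times(c+L)}$ has columns $N_{j,\ell}+x^\delta z_{j,\ell+1}-z_{j,\ell}$.

Both have degree at most $\delta$. Let $\varphi:R^{r+L}\to R^r$ be the identity on $R^r$ and send $z_{j,\ell}$ to $N_{j,\ge\ell}$ for $1\le \ell\le L_j$.

**Proposition 4.1.** The map $\varphi$ induces an isomorphism $M(N^\sharp)\cong M(N)$. The left kernel of $N^\sharp$ consists of the rows $w\varphi$ with $wN=0$. For such $w\ne0$, the last $L$ entries of $w\varphi$ have degree less than $\deg w$.

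*Proof.* The map $\varphi$ sends column $(j,0)$ of $N^\sharp$ to $N_j$ and kills the other columns. By descending induction on $\ell$, those other columns generate all the elements $z_{j,\ell}-N_{j,\ge\ell}$ with $1\le\ell\le L_j$. So they generate $\ker\varphi$. This proves the first two claims.

If $wN_j=0$, then $x^{\ell\delta}\,wN_{j,\ge\ell}=-w\,(N_j\bmod x^{\ell\delta})$. Comparing degrees proves the third. ∎

**Proposition 4.2** (submodules). Let $P\in R^{m\times m}$ be nonsingular and let $G\in R^{m\times k}$, $1\le k\le m$, both of degree at most $D$. Let $X\subseteq M(P)$ be generated by the columns of $G$. In $O(C(m,D))$ operations one can compute matrices $P',Q'$ of degree at most $\lceil mD/k\rceil$ such that:

1. $P'$ is square and nonsingular, of size at most $2k$.
2. There is an isomorphism $\iota:M(P')\to X$ with $\iota(e_i)=Ge_i$ for $i\le k$.
3. If $v\in M(P')$ has order $g$ and representative $y$, then $\iota(v)$ has representative $Q'y\bmod g$.

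*Proof.* Compute a kernel basis $\binom QB$ of $(P\ \ {-G})$ by Fact 2.2, so that $PQ=GB$. The columns of the $k\times k$ matrix $B$ generate $\{b:Gb\in PR^m\}$. Hence $G$ induces an isomorphism $M(B)\cong X$.

Put $\delta=\lceil mD/k\rceil$ and $L_j=\lfloor d_j/\delta\rfloor$, where $d_j$ is the degree of the $j$th column of $\binom QB$. Then $L\le mD/\delta\le k$. Using these $L_j$ for both blocks, set $P'=B^\sharp$ and $Q'=Q^\flat$. By Proposition 4.1, $G\varphi$ induces an isomorphism $\iota:M(P')\to X$. Since $X$ is a torsion module, $P'$ is nonsingular. This proves the first two claims.

For the third, extend $G$ to a matrix $G'$ by
$$G'z_{j,\ell}=GB_{j,\ge\ell}-PQ_{j,\ge\ell}.$$
This formula also holds for $\ell=0$ and $\ell=L_j+1$, where both sides vanish. Applying $G'$ to column $(j,\ell)$ of $P'$ therefore gives
$$GB_{j,\ell}-(GB_{j,\ell}-PQ_{j,\ell})=PQ_{j,\ell}.$$
So $G'P'=PQ'$. Moreover, $G'$ agrees with $G\varphi$ modulo $PR^m$, so it induces $\iota$. Hence
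$$P^{-1}G'v=Q'P'^{-1}v\equiv Q'y/g\pmod{R^m}.$$
The matrix $G'$ is never computed. ∎

The next proposition uses the factorization of Zhou and Labahn [20]. Their algorithm handles unbalanced degrees at the price of a factor $\log m$, which is the obstacle discussed in [14]. For a uniform degree bound, Proposition 4.1 removes this factor.

**Proposition 4.3** (quotients). Let $B\in R^{r\times m}$ have rank $r$ and degree at most $d$. In $O(C(m,d))$ operations one can compute $T\in R^{r\times r}$ of degree at most $d$ with $TR^r=BR^m$.

*Proof.* We may assume $r<m$. Compute a right kernel basis $N$ of $B$. Form $N^\sharp$ with $\delta=d$ and $L_j=\lfloor\deg N_j/d\rfloor$, so that $L\le r$. Since $M(N^\sharp)\cong M(N)$ has rank $r$, the matrix $N^\sharp$ has full column rank.

Fact 2.2, applied to the transpose of $N^\sharp$, gives a row reduced basis of its left kernel. Let $W\in R^{r\times m}$ consist of the first $m$ columns of this basis. By Proposition 4.1, $W$ is a basis of the left kernel of $N$. It is still row reduced, since the deleted entries of each row have smaller degree than the row. As $BN=0$, we have $B=TW$ for some $T$ with $\deg T\le d$.

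The quotient of $R^{1\times m}$ by the left kernel of $N$ is torsion free, hence free. So $W$ has a right inverse over $R$. Consequently $BR^m=TR^r$, and $W(0)$ has rank $r$. Find $r$ columns $J$ such that $W_J(0)$ is invertible, and compute $T=B_JW_J^{-1}\bmod x^{d+1}$ by Newton iteration. ∎

## 5 Algorithm

Fix an integer constant $\lambda$ with
$$\lambda^{\omega-2}\ge4\cdot12^\omega. \tag{9}$$
The following algorithm returns a cyclic decomposition of $M(P)$.

**Algorithm** DECOMPOSE (nonsingular $P\in R^{m\times m}$, degree bound $d\ge1$)

- **Step 1.** Compute the flag polynomials $f_1,\dots,f_m$ and factor them over a coprime base $\mathcal Q$.
- **Step 2.** If $m\le\lambda$, put $k=0$ and $h=(f_1\cdots f_m)^2$. Otherwise put $k=\lceil m/\lambda\rceil$ and define $h$ by (8).
- **Step 3.** Compute a window form modulo $h$. Let $\mathcal L$ list the pairs $(g_j,\,y_j\bmod g_j)$ with $j>k$ and $g_j\ne1$. If $m\le\lambda$, return $\mathcal L$.
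- **Step 4.** Compute $u_1,\dots,u_k$ by (5). Form the matrix $G$ of Theorem 3.1 with $D=2\lambda d$, and pad it with zero columns to exactly $3k$ columns. Compute $P',Q'$ by Proposition 4.2.
- **Step 5.** For each pair $(g,y)$ returned by DECOMPOSE$(P',2\lambda^2d)$, add $(g,\,Q'y\bmod g)$ to $\mathcal L$. Return $\mathcal L$.

It remains to implement Steps 1 and 3, and to pass from a cyclic decomposition to the invariant factors.

### 5.1 Computing the flag polynomials

We adapt the recursion of [13], with $\lambda$ blocks in place of two. This absorbs the constant factors lost in linearization.

**Proposition 5.1.** The flag polynomials can be computed in $O(C(m,d))$ operations.

*Proof.* If $m\le\lambda$, make $P$ upper triangular by unimodular column operations and read off the diagonal. This takes a constant number of extended gcds and products in degree $O(d)$.

Otherwise, split $\{1,\dots,m\}$ into $\lambda$ consecutive blocks, of sizes between $m/(2\lambda)$ and $2m/\lambda$. Consider a block $\{a+1,\dots,a+b\}$. The last $m-a$ rows of $P$ present $M/F_a$. Proposition 4.3 replaces them by a square matrix of degree at most $d$, on the same generators.

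Apply Proposition 4.2 to the first $b$ of these generators. We obtain a presentation of $F_{a+b}/F_a$ of size at most $4m/\lambda$ and degree at most $2\lambda d$. Its first $b$ generators are $e_{a+1},\dots,e_{a+b}$, so its first $b$ flag polynomials are $f_{a+1},\dots,f_{a+b}$. Compute them recursively.

The work outside the $\lambda$ recursive calls is $O(C(m,d))$. By (9),
$$\lambda\cdot(4/\lambda)^\omega\cdot2\lambda\le1/2.$$
At depth $i$ the degree bound is $(2\lambda)^id$, so the total work at that depth is $O(2^{-i}(i+1)^\gamma C(m,d))$. The sum over $i$ is $O(C(m,d))$. ∎

### 5.2 Computing a window form

We halve the window recursively, so the depth depends on $\deg h$ and not on $m$. To avoid factoring $h$, we use the directed evaluation strategy of van der Hoeven and Lecerf [9], adapted to moduli that need not be squarefree.

**Proposition 5.2.** If $\deg P\le D$ and $\deg h\le D$, a window form of $P$ modulo $h$ can be computed in $O(C(m,D))$ operations.

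*Proof.* Assume $h\ne1$. A *task* is a pair $(q,t)$, with $q$ monic and nonconstant and $t\ge1$. Its *modulus* is $q^t$. It asks for $U,Y$ invertible modulo $q^t$ such that
$$UPY\equiv\operatorname{diag}(q^{a_1},\dots,q^{a_m})\pmod{q^t},\qquad0\le a_i\le t,$$
and for $V=U^{-1}\bmod q^t$.

*Irreducible $q$.* For $t=1$, use block Gaussian elimination [10], which takes $O(m^\omega)$ operations in the field $R/(q)$.

For $t>1$, put $a=\lfloor t/2\rfloor$ and solve the problem modulo $q^a$. After a permutation, $UPY\equiv\operatorname{diag}(\Delta,0)\pmod{q^a}$, where $\Delta$ is diagonal with entries $q^{a_i}$, $a_i<a$. The matrices $U,Y$ remain invertible modulo $q^t$, and we can write
$$UPY\equiv\begin{pmatrix}\Delta W&\Delta W'\\q^aZ&q^aZ'\end{pmatrix}\pmod{q^t},\qquad W\equiv I\pmod q.$$
Invert $W$ by Newton iteration and multiply on the right by $\begin{pmatrix}W^{-1}&-W^{-1}W'\\0&I\end{pmatrix}$. The top block row becomes $(\Delta\ \ 0)$. Since $q^a\Delta^{-1}$ is a polynomial matrix, a block row operation clears the lower left block. This leaves
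$$\operatorname{diag}\bigl(\Delta,\ q^a(Z'-ZW^{-1}W')\bigr).$$
Now solve the problem for $Z'-ZW^{-1}W'$ modulo $q^{t-a}$. At the end, obtain $V$ by elimination modulo $q$ and Newton iteration.

The recursion has $O(\log(2t))$ levels, and the precisions on each level sum to at most $t$. So for $\deg q^t\le D$, and with $P$ reduced modulo $q^t$, the task costs
$$O\bigl(m^\omega\deg(q^t)\log^{O(1)}(2D)\bigr). \tag{10}$$

*Arbitrary $q$.* Run the same procedure while maintaining a divisor $b$ of $q$ that is coprime to $q/b$. Initially $b=q$. All congruences are taken modulo powers of $b$ in place of powers of $q$. Since $q/b$ is a unit modulo these powers, the divisions by powers of $q$ remain possible.

Whenever elimination tests an entry $\zeta$ for zero, compute a coprime base of $b$ and $\gcd(\zeta,b)$, and write $b=\prod_ib_i^{c_i}$. There are two cases.

- Some $b_i$ has degree greater than $\frac12\deg q$. Then $c_i=1$, and $\zeta$ is either zero or a unit modulo $b_i$. Continue with $b:=b_i$, and postpone the tasks $(b_l,c_lt)$ for $l\ne i$.
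- No $b_i$ has such a degree. Postpone all tasks $(b_l,c_lt)$ and abandon the present task.

Congruences already obtained stay valid when $b$ shrinks. Elimination uses only block matrix identities and inverts only its pivots. It is therefore valid over $R/(b)$ when every tested entry is zero or a unit. So a run that finishes diagonalizes $P$ modulo $b^t$ for its final $b$. Each test costs $O(\deg q\,\log^{O(1)}(2D))$, so (10) still bounds the run.

*All tasks.* Start with the task $(h,1)$ and process the postponed tasks generation by generation. Between runs, the finished moduli $b^t$ and the pending moduli are pairwise coprime with product $h$. So the moduli in one generation have total degree at most $D$. We reduce $P$ modulo all of them simultaneously. The degree of $q$ at least halves from a task to those it postpones, so there are at most $1+\log D$ generations. By (10), the total cost is $O(C(m,D))$.

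For each finished modulus $b^t$, sort the exponents so that $a_1(b)\ge\dots\ge a_m(b)$. Put $g_j=\prod_bb^{a_j(b)}$. Modulo $b^t$, the $j$th diagonal entry is $g_j$ times a unit, which we absorb into $V$. Chinese remaindering of the matrices $V$ and $Y$ gives (6). ∎

### 5.3 Merging the summands

**Proposition 5.3.** From a cyclic decomposition of $M(P)$ with at most $2m$ terms, one can compute in $O(C(m,d))$ operations a cyclic decomposition whose orders are the nontrivial invariant factors.

*Proof.* Let the terms be $(g_j,y_j)$, and factor the $g_j$ over a coprime base. For each base element $q$, list the indices $j$ with $q\mid g_j$ as $j(q,1),j(q,2),\dots$, so that the corresponding exponents $c(q,1),c(q,2),\dots$ of $q$ are nonincreasing. With $q$ ranging over the base elements whose list has at least $i$ entries, define $\tilde s_i$ and $\tilde y_i$ by
$$\tilde s_i=\prod_qq^{c(q,i)},\qquad\tilde y_i\equiv y_{j(q,i)}\pmod{q^{c(q,i)}},\qquad\deg\tilde y_i<\deg\tilde s_i.$$

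In $(K(x)/R)^m$, the $q$-parts of $R\,\tilde y_i/\tilde s_i$ and of $R\,y_{j(q,i)}/g_{j(q,i)}$ coincide, since both are generated by $y_{j(q,i)}/q^{c(q,i)}$. So we have only regrouped the $q$-parts of the given summands. The result is a cyclic decomposition with $\tilde s_{i+1}\mid\tilde s_i$, and hence $\tilde s_i=s_i$.

Since $\sum_j\deg g_j\le md$, the work is quasi-linear in $md$ for each of the $m$ coordinates. Now apply (2). ∎

**Time complexity.** Step 1 costs $O(C(m,d))$ by Proposition 5.1 and (2). In both cases of Step 2 we have $\deg h\le2\lambda d$, so Step 3 has the same cost by Proposition 5.2.

Suppose $m>\lambda$, so that $m/\lambda\le k\le2m/\lambda$ and $3k\le m$. The moduli in (5) have total degree at most $md$. Hence the $u_j$ and $G$ cost $O(C(m,d))$, by Fact 2.1 and (2). Proposition 4.2 is applied with $3k$ columns and degree bound $4\lambda d$. It returns $P'$ of size $m'\le12m/\lambda$, and the degrees of $P'$ and $Q'$ are at most
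$$\lceil4\lambda dm/(3k)\rceil\le2\lambda^2d.$$

By induction, the output has at most $m+2m'\le2m$ terms. The recursive call returns at most $2m'\le m$ representatives, of total degree at most $\dim_KX\le md$. Together they have at most $2m$ slices of length $d$. We multiply $Q'$ by the matrix of these slices, reassemble the columns, and reduce each one modulo its order. So Step 5 costs $O(C(m,d))$ outside the recursive call.

By (9), $(12/\lambda)^\omega\cdot2\lambda^2\le1/2$. The call at depth $i$ therefore costs $O(2^{-i}(i+1)^\gamma C(m,d))$, and the total is $O(C(m,d))$.

**Theorem 5.1.** Let $K$ be any field, and let $P\in K[x]^{m\times m}$ be nonsingular of degree at most $d$, where $d\ge1$. The Smith form of $P$, and a cyclic decomposition of $M(P)$ whose orders are the nontrivial invariant factors, can be computed deterministically in
$$O\bigl(m^\omega d\log^\gamma(2d)\bigr)$$
field operations, where $\gamma$ is an absolute constant.

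*Proof.* We show by induction on $m$ that DECOMPOSE is correct. If $m\le\lambda$, then $h=(s_1\cdots s_m)^2$. Proposition 3.2 applies with $k=0$, and $X=hM=0$. So $\mathcal L$ is a cyclic decomposition.

If $m>\lambda$, then $D=2\lambda d\ge2md/k$. By Theorem 3.1 and Proposition 3.2, Step 3 decomposes a direct complement of the module $X$ generated by $G$. By Proposition 4.2 and induction, Step 5 decomposes $X$.

Proposition 5.3 then gives the invariant factors. The cost was bounded above. ∎

## 6 Special case of characteristic matrices

Let $A\in K^{n\times n}$ and $P=xI-A$. Then $M(P)$ is $K^n$ with $x$ acting as $A$, and a constant vector stands for itself. The Frobenius form of $A$ is the block diagonal matrix of the companion matrices of the nontrivial $s_i$.

**Theorem 6.1.** Over any field $K$, the Frobenius normal form of $A\in K^{n\times n}$, and an invertible matrix $T$ such that $T^{-1}AT$ is this form, can be computed deterministically in $O(n^\omega)$ field operations.

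*Proof.* Apply Theorem 5.1 with $m=n$ and $d=1$. In $O(n^\omega)$ operations it returns pairs $(s_i,y_i)$. Since $\deg y_i<\deg s_i$, the polynomial vector $v_i=(xI-A)y_i/s_i$ is constant. We have $K^n=\bigoplus_iK[A]v_i$, with $v_i$ of order $s_i$. So we may take for the columns of $T$ the vectors $A^\ell v_i$, $0\le\ell<\deg s_i$.

These vectors are the first coefficients of the expansion
$$y_i/s_i=(xI-A)^{-1}v_i=\sum_{\ell\ge0}A^\ell v_i\,x^{-\ell-1}.$$
Since $\sum_i\deg s_i=n$, power series division gives all of them in $n^2\log^{O(1)}(2n)=O(n^\omega)$ operations. ∎

For $u_1,\dots,u_r\in K^n$, let $\delta_j$ be the dimension added by $u_j$ to the $A$-invariant subspace generated by $u_1,\dots,u_{j-1}$. The *maximal Krylov basis* consists of the vectors $A^\ell u_j$ with $0\le\ell<\delta_j$ [15].

**Corollary 6.1.** Each of the following can be done deterministically in $O(n^\omega)$ operations.

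1. Compute the minimal polynomial of $A$ and a vector of that order.
2. Decide whether two $n\times n$ matrices are similar, and find a conjugating matrix if they are.
3. Compute $f(A)$ for a polynomial $f$ of degree at most $n$.
4. Compute the maximal Krylov basis of $r\le n$ given vectors.

*Proof.* The first item is given by $s_1$ and $v_1$. For the second, compare the two Frobenius forms and compose the transformations.

For the third we use the reduction of Giesbrecht [7]. On the block of $s_i$, the columns of $f(T^{-1}AT)$ are the residues $x^\ell f\bmod s_i$ for $\ell<\deg s_i$. All of them cost $O(n^2)$. Then conjugate by $T$.

For the fourth, let $U=(u_1\cdots u_r)$. The matrix $\begin{pmatrix}I_r&0\\-U&xI-A\end{pmatrix}$ presents $K^n$ with $u_1,\dots,u_r$ as its first generators. So $\delta_j=\deg f_j$, which Proposition 5.1 computes. Multiplying a vector by the Frobenius form costs $O(n)$. Hence the at most $n$ required iterates of the columns of $T^{-1}U$ cost $O(n^2)$. Multiplying them by $T$ gives the basis. ∎

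## 7 Conclusions and discussions

The Frobenius form determines the determinant, whose exponent is that of matrix multiplication [3, Section 16.4]. Theorem 6.1 gives a reduction in the other direction that loses only a constant factor. Two properties of the unfoldings make this possible. Bars that end inside a window can always be converted to summands. The remaining generators can be folded at all primes at once, with total degree bounded by that of the determinant.

The result has three limitations. First, the constant in (9) is large and grows as $\omega$ approaches $2$, so we make no claim of practical efficiency. Second, we count field operations and do not bound coefficient growth over $\mathbb Q$. Third, Theorem 5.1 gives an explicit isomorphism $\bigoplus_iR/(s_i)\to M(P)$, but not unimodular matrices that diagonalize $P$. It would be interesting to know whether these can be found within the same bound.
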